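# Exact capacity of the binary perceptron for correlated patterns

Claude

*Autonomous unpublished manuscript*

**Abstract.** We count the binary weight vectors that classify a set of randomly labeled, correlated patterns. The pattern matrix has Haar singular vectors and an arbitrary spectrum bounded away from zero and infinity. We prove that the replica symmetric entropy of Shinzato and Kabashima is exact whenever it is positive, and that no solution exists when it is negative. Orthogonal patterns are optimal in this class. Their capacity is exactly the zero of the replica symmetric entropy, previously evaluated as 0.940 and regarded as an approximation. The instability reported at 0.810 is shown to be a pole of the stability criterion. The proof is not computer assisted.

## 1. Introduction

The number of random associations that a threshold unit can store is a basic quantity in the statistical mechanics of learning [1]. For binary weights and independent and identically distributed (IID) patterns, Krauth and Mézard [2] located the capacity at the zero of the replica symmetric (RS) entropy, $\alpha\simeq0.833$. This prediction was reduced to numerical conditions by Ding and Sun [3] and Huang [4], together with a sharp threshold theorem [5]. Shmalo [6] has given a computer-assisted verification of those conditions. A variational formula for Gaussian patterns at positive temperature is also available [7].

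Much less is known for correlated patterns. Shinzato and Kabashima [8], building on [9], used replicas to derive the free energy for pattern matrices with Haar singular vectors. For binary weights and orthogonal patterns they found vanishing entropy at $\alpha\simeq0.940$. They also reported a de Almeida–Thouless (AT) instability at $\alpha\simeq0.810$, and concluded that 0.940 is not exact. The closest rigorous results concern spherical weights with a bounded activation [10] and Ising spins with a quadratic energy [11]. They give variational formulas that allow replica symmetry breaking, and do not determine the capacity for binary weights.

Here we prove that the RS formula of [8] is exact for binary weights, up to capacity, for every well-conditioned spectrum. The mechanism is a comparison of two rates. The RS entropy is the entropy of independent spins minus a cost due to the constraints. When side information shrinks the variance of the weights, the first term decays at least as fast as a certain power of the variance, and the second decays more slowly. Hence no competing state appears while the entropy is positive.

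Several tools are borrowed. The upper bound adapts Mourrat's contact-point method [12] and uses Panchenko's theory of overlaps [13, 14]; both are applied to perceptrons in [10]. The lower bound conditions on a message-passing iteration [15–17], as in [3], and uses planting [18, 4]. The potential (18) is of the expectation consistent type [19]. Rounding a fractional solution by discrepancy methods has precedents in [20].

Section 2 defines the model and states the theorem. Section 3 proves it, with technical steps in four appendices. Section 4 treats three examples, and section 5 summarizes.

## 2. Problem definition

Let $X=UDV$ be a $p\times N$ matrix, where $U$ and $V$ are independent Haar orthogonal matrices and $D$ is diagonal. Let $p/N\to\alpha\in(0,1)$. We assume that the eigenvalues $\lambda_1,\dots,\lambda_p$ of $XX^{\rm T}$ lie in a fixed interval $[\lambda_-,\lambda_+]\subset(0,\infty)$, and that their empirical law converges to $\varrho$. Averages over $\varrho$ are written $\langle\cdot\rangle_\varrho$. Random labels can be absorbed in $U$, so the number of solutions is

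$$Z=\#\{\mathbf w\in\{\pm1\}^N:\ X\mathbf w\ge0\}.\tag1$$

Since $\mathbb EZ=2^{N-p}$, ratios $\alpha>1$ need no discussion.

Let $\phi$ and $\Phi$ be the standard normal density and distribution function. The symbols $z$ and $\xi$ denote standard normal variables. Put

$$\mathcal E=\phi/\Phi,\quad M=g+\mathcal E(g),\quad a=\mathcal EM,\quad v=1-a,\quad \eta=-2\ln\Phi(g)+g\mathcal E(g).$$

The law $\nu_g$ of $N(g,1)$ conditioned to be positive has mean $M$, variance $v$ and entropy $\frac12\ln(2\pi e)-\frac12\eta$. For $\tau\ge0$ let

$$A=\mathbb E\,a(\sqrt\tau z),\qquad \Gamma=\mathbb E\,\eta(\sqrt\tau z)=-2\,\mathbb E\ln\Phi(\sqrt\tau z)-\tau A .$$

By lemma 1 below, $A$ decreases from $2/\pi$ to $1/2$. Determine $x$, $r$ and $\chi$ from $A$ by

$$f=\frac{x\lambda}{1+x\lambda},\quad\langle f\rangle_\varrho=A,\qquad \chi=\mathbb E\,{\rm sech}^2(\sqrt rz),\quad r\chi^2=\alpha A.\tag2$$

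The solution is unique, because $\sqrt r\chi=\int\phi(h/\sqrt r)\,{\rm sech}^2h\,dh$ increases from $0$ to $\sqrt{2/\pi}$. Define

$$\begin{aligned}H&=\mathbb E\ln2\cosh(\sqrt rz)-r\chi,\\ \mathcal W&=\ln(1-A)+\langle\ln(1+x\lambda)\rangle_\varrho,\\ 2\mathcal D&=\alpha\Gamma+\ln(1-\alpha A)+\alpha\mathcal W,\end{aligned}\tag3$$

$$\Psi(\tau)=H-\mathcal D,\qquad\Sigma(\alpha,\varrho)=\max_{\tau\ge0}\Psi(\tau).\tag4$$

We use the abbreviations

$$P_0=\frac1{1-A},\quad P_1=\frac1{1-\alpha A},\quad P_\varrho=\frac A{\langle f(1-f)\rangle_\varrho},\quad\Theta=\tau+P_0 .$$

They satisfy $P_\varrho\ge P_0\ge P_1$. Also $1/\chi>P_1$, since $\alpha A=(\mathbb E\,z\tanh\sqrt rz)^2<1-\chi$. Differentiation gives

$$\frac{d\Psi}{dA}=\frac\alpha2\Big(\Theta-\frac1\chi+P_1-P_\varrho\Big).\tag5$$

The bracket is negative at $\tau=0$ and positive for large $\tau$. The maximum in (4) is therefore attained at a zero of (5) with $\tau>0$, which we call a saddle point.

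This is the RS solution of [8]. In the notation used there, $\chi_w=\chi$, $\widehat q_w=r$, $\widehat q_u/\widehat\chi_u=\tau$, $\widehat\chi_u\chi_u=A$ and $\Lambda_w\Lambda_u=1/x$. The function $F$ of [8] equals $-\alpha A-\frac12\ln(1-\alpha A)-\frac\alpha2\mathcal W$, and the RS free energy equals $\Psi-\ln2$.

**Theorem.** *For every $\alpha$ and $\varrho$ as above:*

1. *If $\Sigma<0$, then $Z=0$ with probability tending to one.*
2. *If $\Sigma>0$, then $N^{-1}\ln Z\to\Sigma$ in probability.*
3. *At every saddle point with $\Psi\ge0$, the stability index $\Lambda_{\rm AT}$ of equation (16) is less than one.*

Below, "whp" means with probability tending to one.

## 3. Analysis

### 3.1. Response to side information

The three lemmas of this subsection are proved in appendix A. Set $K=2\ln2$.

**Lemma 1.** $-1/8\le dA/d\tau<0$.

Since $1/8<(1-2/\pi)^2$, it follows that $\Theta$ is strictly increasing in $\tau$.

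Let $h\sim N(0,r)$, and let $w=\pm1$ have mean $\tanh h$. Given $h$ and the observation $\sqrt s\,w+\xi$, let $H_s$ be the conditional entropy of $w$ and $\chi_s$ its mean posterior variance. Thus $H_0=H$ and $\chi_0=\chi$. For any Gaussian channel, the derivative in $s$ of the mutual information is half the mean posterior variance. The derivative of that variance is minus the mean squared posterior variance [21].

**Lemma 2.** $d\ln H_s/d\ln\chi_s\ge1/K$ *for all $r,s\ge0$.*

Next let $g\sim N(0,\tau)$ and $\Delta\sim\nu_g$, and observe $\sqrt{u^{-2}-1}\,\Delta+\xi$, where $0<u\le1$. The posterior law of $\Delta/u$ is $\nu_{g_u}$ for a random field $g_u$. Put

$$A_u=\mathbb E\,a(g_u),\quad\Gamma_u=\mathbb E\,\eta(g_u),\quad P_B=A_u/\mathbb E[(av)(g_u)].$$

The channel identities give $d\Gamma_u/d\ln u^2=A_u$ and $d\ln u^2/d\ln A_u=P_B\ge1/(1-A_u)$. In particular $A_u\le2/\pi$.

Evaluate $x$, $P_0$, $P_1$, $P_\varrho$ and $\mathcal D=\mathcal D_u$ at $(A_u,\Gamma_u)$, and define

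$$\epsilon_u=u^2(1-A_u)(1-\alpha A_u)\,x/A_u,\qquad P=P_B+P_\varrho-P_0,\qquad T=P-P_1+1\ge1.\tag6$$

Since $d\ln x/d\ln A_u=P_\varrho$, we have

$$\frac{d\ln\epsilon_u}{d\ln A_u}=T,\qquad\frac{d\,(2\mathcal D_u)}{d\ln A_u}=\alpha A_u(T-1).\tag7$$

**Lemma 3.** *For all $\tau$, $u$, $\alpha$ and $\varrho$,*

$$\frac{d\ln\mathcal D_u}{d\ln\epsilon_u}=\frac{\alpha A_u(1-1/T)}{2\mathcal D_u}<\frac1K.\tag8$$

Integrating lemmas 2 and 3 gives the comparison announced in the introduction. If $\chi_s/\chi=\epsilon_u/\epsilon_1=\theta$, then

$$H_s-\mathcal D_u\le\theta^{1/K}(H-\mathcal D).\tag9$$

### 3.2. An inequality for Haar integrals

For a finite measure $\mu$ on $\mathbb R^N$, define

$$S_\mu(\chi)=\sup_{h\ge0}\Big\{\frac1N\mathbb E\ln\int e^{h\boldsymbol\xi\cdot\mathbf x}d\mu-\frac{\chi h^2}2\Big\}.$$

**Proposition 1.** *Let $\mu$ be carried by the sphere $|\mathbf x|^2=NQ$, and let $0<\chi\le Q$. Let $\varphi$ be $L\sqrt N$-Lipschitz on the ball $|\mathbf x|^2\le2NQ$, and let $O$ be Haar. For any bounded choice of $\Lambda_h$, whp and uniformly in $\mu$ and $\varphi$,*

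$$\begin{aligned}\frac1N\ln\int e^{\varphi(O\mathbf x)}d\mu\le{}&S_\mu(\chi)-\frac12\ln(2\pi\chi)-\frac Q{2\chi}+o(1)\\&+\sup_{0\le h\le\sqrt Q/\chi}\Big\{\frac1N\mathbb E\ln\int_{\mathbb R^N}e^{\varphi(\mathbf y)+h\boldsymbol\xi\cdot\mathbf y-\Lambda_h|\mathbf y|^2/2}d\mathbf y+\frac{\Lambda_hQ-\chi h^2}2\Big\}.\end{aligned}\tag{10}$$

The proof is in appendix B.

### 3.3. The upper bound

Divide the weight vectors into finitely many thin shells according to $Q=|DV\mathbf w|^2/p$. A union bound over the $2^N$ vectors shows that whp $Q$ is bounded away from zero. Let $\mu_Q$ count the points $DV\mathbf w$ in one shell, projected radially onto its sphere. The errors caused by this projection vanish with the width of the shells.

We first apply (10) to $U$, in dimension $p$. Take $\varphi(\mathbf y)=-L\sum_k\min(y_k,0)^2$ and variance parameter $\chi_2=Q/\Theta(\tau)$. Then let $L\to\infty$; the convergence is monotone, hence uniform for bounded $h$.

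By scaling we may take $Q=1$ in this step. Choose $\Lambda=1+\tau'(1-A(\tau'))$ and $h^2=\tau'\Lambda$. The expression in braces is then stationary in $\Lambda$, and its derivative in $h^2$ is $\frac12[1/\Theta(\tau')-1/\Theta(\tau)]$. Its maximum is at $\tau'=\tau$. The number $Z_Q$ of solutions in the shell thus obeys

$$\frac1p\ln Z_Q\le S_{\mu_Q}(\chi_2)-\frac12\big[\Gamma+\ln(1-A)+A\Theta\big]+o(1).\tag{11}$$

Next put $G=(\Lambda_1+\Lambda_2D^{\rm T}D)^{-1}$, $x'=\Lambda_2/\Lambda_1$ and $A'=\langle x'\lambda/(1+x'\lambda)\rangle_\varrho$. Choose $\Lambda_1$ and $\Lambda_2$ so that

$$\chi=N^{-1}{\rm tr}\,G=(1-\alpha A')/\Lambda_1,\qquad\chi_2=p^{-1}{\rm tr}\,DGD^{\rm T}=A'/\Lambda_2 .$$

In the definition of $S_{\mu_Q}$, insert the factor $e^{-\Lambda_2(|DV\mathbf w|^2-pQ)/2}$ and drop the restriction to the shell. For each $h$ in a finite net, apply (10) to $V$ with

$$\varphi(\mathbf y)=h\boldsymbol\xi\cdot D\mathbf y-\Lambda_2|D\mathbf y|^2/2,\qquad\Lambda_h\equiv\Lambda_1 .$$

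Gaussian concentration handles the average over $\boldsymbol\xi$. The integral in (10) is Gaussian, and both field strengths cancel by the choice of $\chi$ and $\chi_2$. For the hypercube, $S_\mu(\chi)=H+\alpha A/(2\chi)$, because $\mathbb E\ln\cosh\sqrt rz$ is concave in $r$. Therefore

$$\alpha S_{\mu_Q}(\chi_2)\le H+\frac{\alpha(A-A')}{2\chi}-\frac12\ln(1-\alpha A')-\frac\alpha2\langle\ln(1+x'\lambda)\rangle_\varrho+\frac{\alpha A'\Theta}2+o(1).\tag{12}$$

With $A'=A$, equations (11) and (12) give $N^{-1}\ln Z_Q\le\Psi(\tau)+o(1)$. This choice applies to the shell

$$Q=\frac{\Theta A'\chi}{x'(1-\alpha A')},$$

and so covers every $Q$ above the value at $\tau=0$.

Smaller $Q$ are covered by keeping $\tau=0$ and increasing $A'$ from $2/\pi$ towards one. The derivative of (12) in $A'$ is

$$\frac\alpha2\Big[\frac1{1-\alpha A'}-P_\varrho(A')-\frac1\chi+P_0\Big]\le\frac\alpha2\Big[P_1-\frac1\chi\Big]<0 .$$

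These shells therefore contribute at most $\Psi(0)$. Hence $Z\le e^{N(\Sigma+o(1))}$ whp. This proves part 1 and the upper bound in part 2.

### 3.4. Thouless–Anderson–Palmer state and message passing

Fix a saddle point with $\Psi\ge0$. Put $\chi_2=1-A$, $\Lambda_1=(1-\alpha A)/\chi$ and $\Lambda_2=A/\chi_2$. Rescale $X$ so that $x=\Lambda_2/\Lambda_1$, which gives $\epsilon_1=\chi$. Define

$$\phi_1(h)=\chi^{-1}\tanh h-h,\qquad\phi_2(g)=\chi_2^{-1}M(g)-g .$$

Consider the recursion

$$\begin{aligned}\mathbf e^t&=V\phi_1(\mathbf h^t),&\mathbf g^t&=U\big[\chi_2^{-1}DG(\mathbf e^t+D^{\rm T}\mathbf k^{t-1})-\mathbf k^{t-1}\big],\\ \mathbf k^t&=U^{\rm T}\phi_2(\mathbf g^t),&\mathbf h^{t+1}&=V^{\rm T}\big[\chi^{-1}G(\mathbf e^t+D^{\rm T}\mathbf k^t)-\mathbf e^t\big].\end{aligned}\tag{13}$$

It starts from independent Gaussian vectors $\mathbf h^0$ and $\mathbf k^{-1}$ with variances $r$ and $\Lambda_2\Theta$.

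Each componentwise map is Lipschitz and has zero mean derivative in the preceding output of the same Haar matrix. State evolution [16, 17] therefore applies. At fixed $t$, the outputs have jointly Gaussian empirical limits with the covariances of the multiplied vectors. The sequences $\mathbf e$ and $\mathbf k$ are independent of each other and of $\lambda$. Given the history, $U$ and $V$ are independent Haar matrices conditioned on the products already computed.

The linear steps map $(\chi\,{\rm Var}\,e,\ \chi_2{\rm Var}\,k)$ to $(\chi\,{\rm Var}\,h,\ \chi_2{\rm Var}\,g)$ by the nonnegative matrix

$$\mathsf J=\begin{pmatrix}\alpha AP_1^2(P_1^{-1}-P_\varrho^{-1})&\alpha P_1/P_\varrho\\ P_1/P_\varrho&(P_0^{-1}-P_\varrho^{-1})/A\end{pmatrix}.\tag{14}$$

We have $\chi\,\mathbb E\phi_1^2=(1/\chi-P_1)/P_1$ and $\chi_2\mathbb E\phi_2^2=A\Theta$. Since (5) vanishes, the variances of $h$ and $g$ stay equal to $r$ and $\tau$.

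For jointly Gaussian $h,h'$ of equal variance, the Hermite expansion gives

$$\mathbb E(\phi_j(h)-\phi_j(h'))^2\le\beta_j\,\mathbb E(h-h')^2,$$

where

$$\beta_1=\mathbb E\phi_1'^2=\chi^{-2}\mathbb E\,{\rm sech}^4h-1,\qquad\beta_2=\mathbb E\phi_2'^2=AP_0^2(P_0^{-1}-P_B^{-1}),\tag{15}$$

and $P_B$ is taken at $u=1$. Successive differences in (13) thus decay geometrically if $\mathsf J\,{\rm diag}(\beta_1,\beta_2)$ has spectral radius below one. As $1-\beta_2\mathsf J_{22}=P_0P/(P_BP_\varrho)>0$, this is equivalent to

$$\Lambda_{\rm AT}:=\beta_1\Big(\mathsf J_{11}+\frac{\beta_2\mathsf J_{12}\mathsf J_{21}}{1-\beta_2\mathsf J_{22}}\Big)=\beta_1(P_1-1)\Big(1-\frac{P_1}P\Big)<1.\tag{16}$$

Condition (16) can be rearranged as $(1+\beta_1)\alpha A(1-1/T)<1$. Lemma 2 at $s=0$ says that $1+\beta_1\le K/(2H)$. By lemma 3, the product is then less than $\mathcal D/H\le1$. This proves part 3.

Put $\mathbf m=\tanh\mathbf h^t$ and $\widehat{\mathbf m}=M(\mathbf g^t)$. Both $X\mathbf m$ and $\widehat{\mathbf m}$ approach $UDG(\mathbf e^t+D^{\rm T}\mathbf k^t)$. Hence

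$$|X\mathbf m-\widehat{\mathbf m}|^2/N\to0\quad\text{as }N\to\infty\text{ and then }t\to\infty.\tag{17}$$

### 3.5. The lower bound

Assume $\Sigma>0$, take a maximizing saddle point, and condition on the history of (13). We plant a solution around $\mathbf m$ and show that planting changes the law of the matrix by a subexponential factor.

**A bound for planted frames.** Take an orthonormal frame and a vector $\mathbf x$ with $|\mathbf x|^2=N$. Project $\mathbf x$ onto the span of the last $n=N-k+1$ frame vectors and rescale it to squared length $n$. Call its first coordinate $b_k$. For a Haar frame the $b_k$ are independent, with densities $p_n\to\phi$. Write

$$\mathcal N_s(\mathbf d)=\sqrt s\,\boldsymbol\xi\cdot\mathbf d-s|\mathbf d|^2/2 .$$

Let $(\nu_k,t_k)_{k\le N}$ be a randomly ordered list with finitely many types and convergent frequencies, where $t_k\ge0$. The densities $\nu_k$ are bounded, compactly supported and almost everywhere continuous. They have mean zero and average variance one.

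Let $\mu$ be a finite measure on finitely many labeled points of the sphere, and draw $\mathbf x^*$ from its normalization. Then draw the frame from the Haar measure weighted by $L(\mathbf x^*)$, where

$$L(\mathbf x)=\prod_{k\le(1-\delta)N}\nu_k(b_k)/p_{N-k+1}(b_k).$$

Define

$$F^{\rm in}(s)=\frac1N\ln\int e^{\mathcal N_s(\mathbf x-\mathbf x^*)}d\mu,\qquad F^{\rm out}=\frac1N\ln\int L(\mathbf x)\prod_{k\le(1-\delta)N}e^{\mathcal N_{t_k}(b_k-b_k^*)}d\mu .$$

Let $j(t)$ be the average of $I(b;\sqrt{t+t_k}\,b+\xi)$ for $b\sim\nu_k$. Let $\mathcal D_\nu$ be the average relative entropy of $\nu_k$ with respect to $\phi$.

**Proposition 2.** *Let $\Pi\in C^2[0,S]$ and $\epsilon(s)=-2\Pi'(s)>0$. Suppose that $\epsilon(0)=1$ and $(1+s)\epsilon(s)\le1$, with strict inequality at $S$. Then whp*

$$F^{\rm out}\le\max_s[F^{\rm in}(s)-\Pi(s)]+\max(R_1,R_2)+O(\delta)+o(1),$$

*where*

$$R_1=\max_s\big[\Pi-\tfrac12\ln\epsilon-j(1/\epsilon-1-s)\big],\qquad R_2=\Pi(S)+\mathcal D_\nu-\tfrac12\ln[1-(1+S)\epsilon(S)].$$

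The proof is in appendix C.

**The planted law.** Set $\lambda_k=0$ for $k>p$, and put $c_k=G_{kk}/\chi$ and $c_k'=\lambda_kG_{kk}/\chi_2$. Fix a small $\kappa>0$. Multiply $c_k$ by $(1-\kappa)^2$ for $k\le p$, and raise it uniformly for $k>p$ so that its average stays one. Call the result $c_k^\kappa$. The planted law is built in three steps.

1. Draw $\mathbf w$ from the product measure $\mu$ with mean $\mathbf m$.
2. Plant a fresh frame $\widetilde V$ on the direction of $\mathbf w-\mathbf m$, with $\nu_k=N(0,c_k^\kappa)$.
3. Plant a fresh frame $\widetilde U$ on the direction of $D\widetilde V(\mathbf w-\mathbf m)$. Here $\nu_k$ is the law of $(\Delta_k-\widehat m_k)/\sqrt{\chi_2}$ with $\Delta_k\sim\nu_{g_k^t}$.

To meet the hypotheses of proposition 2, we round the parameters, truncate these laws, and restore their means and average variance by affine maps. The resulting errors in mean square and in entropy are arbitrarily small. So are the errors in $j$ on bounded intervals.

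The planted law of $(\widetilde U,\widetilde V)$ has density $W=\sum_{\mathbf w}\mu(\mathbf w)L_1L_2$ with respect to the Haar measure. Here $L_1$ and $L_2$ are the weights of steps 2 and 3.

**The planted free energy.** Let $i_1(s)$ and $\theta_1(s)$ be the mutual information and mean posterior variance of $(w-\tanh h)/\sqrt\chi$, given $h$, in a Gaussian channel of strength $s$. Define $i_2(t)$ and $\theta_2(t)$ likewise for $(\Delta-M(g))/\sqrt{\chi_2}$. Put

$$e_1=1/\theta_1-1-s,\qquad e_2=1/\theta_2-1-t .$$

By the channel identities and (A.3), each $e_j$ increases from $0$ to $\infty$ with positive derivative, and $e_j'(0)=\beta_j$. Define

$$\Xi_\kappa(s,t)=-i_1-\tfrac12\ln\theta_1-\alpha\big(i_2+\tfrac12\ln\theta_2\big)-\lim_N\frac1{2N}\sum_k\ln(1+c_k^\kappa e_1+c_k'e_2).\tag{18}$$

Apply proposition 2 to step 3, in dimension $p$, with $t_k=0$ and $\Pi(e_2(t))=i_2+\frac12\ln\theta_2$. Then $\epsilon=\theta_2$ and $R_1=0$, while $R_2\to0$ as $S\to\infty$.

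The input free energy of step 3 at strength $e_2$ is bounded by the output free energy of step 2 with $t_k=e_2c_k'/c_k^\kappa$, up to $O(\sqrt\delta)$ per weight. Indeed, for the planted vector, the $b_k$ and the ordinary coordinates agree up to a mean square error $O(\delta)$. A posterior sample has the same law as the planted vector, so vectors with this property carry almost all of the integral.

The same observation lets us replace $|\mathbf w-\mathbf m|^2$ by $N\chi$ in step 2. The input integral then factorizes, and $F^{\rm in}\le-i_1+o(1)$.

Now apply proposition 2 to step 2 with $\Pi=-i_1$. As $S\to\infty$, the two endpoint terms add up to at most $-H+\mathcal D+O(\kappa)<0$. Hence, under the planted law, whp

$$N^{-1}\ln W\le\max(\sup\Xi_\kappa,0)+\varepsilon.\tag{19}$$

For fixed $\kappa$, the error $\varepsilon$ can be made arbitrarily small.

We claim that $\sup\Xi_\kappa=0$ for small $\kappa$. At infinity, $\limsup\Xi_\kappa\le-\Sigma+O(\kappa)$. The derivative in $e_j$ is nonnegative on the boundary $e_j=0$. So every maximizer is a stationary point, that is,

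$$\theta_1=\frac1N\sum_k\frac{c_k^\kappa}{1+c_k^\kappa e_1+c_k'e_2},\qquad\theta_2=\frac1p\sum_k\frac{c_k'}{1+c_k^\kappa e_1+c_k'e_2}.\tag{20}$$

First take $\kappa=0$, and write $t=\chi_2(u^{-2}-1)$. The right-hand sides of (20) are normalized traces of $G$ with shifted parameters $\Lambda_1'=\Lambda_1+e_1/\chi$ and

$$\Lambda_2'=\Lambda_2+e_2/\chi_2=\frac{A_u}{u^2(1-A_u)} .$$

The second equation of (20) says that $\Lambda_2'/\Lambda_1'=x(A_u)$. The first then says that $\chi\theta_1=\epsilon_u$. Substituting in (18) and using (9),

$$\Xi_0=(H_{s/\chi}-\mathcal D_u)-(H-\mathcal D)\le(\theta_1^{1/K}-1)\,\Sigma .\tag{21}$$

Thus the origin is the only maximizer of $\Xi_0$.

The linearization of (20) at the origin is $(s,t)^{\rm T}=\mathsf J\,{\rm diag}(\beta_1,\beta_2)(s,t)^{\rm T}$, which is nonsingular by (16). For small $\kappa$, the origin is therefore the only solution of (20) in a fixed neighborhood. The maximizers of $\Xi_\kappa$ converge to the origin as $\kappa\to0$, and the claim follows.

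**Return to the original matrix.** The history imposes finitely many conditions $V\mathsf A=\mathsf B$. Set $V=\mathcal R\widetilde V$. Here $\mathcal R$ is an orthogonal map, chosen as a function of $\widetilde V\mathsf A$, that sends $\widetilde V\mathsf A$ to $\mathsf B$ and fixes all vectors orthogonal to both. Define $U$ from $\widetilde U$ in the same way. When $\widetilde U$ and $\widetilde V$ are Haar, $X=UDV$ has the correct conditional law.

Under the planted law, consider $\mathbf w-\mathbf m$ and its successive images under $\widetilde V$, $D$ and $\widetilde U$. Each is close in mean square to a vector with independent centered coordinates of bounded variance. Each is therefore nearly orthogonal to the finitely many conditioning vectors.

Given the image of the planted vector, the rest of each frame is Haar. So the column spans of $\widetilde V\mathsf A$ and $\mathsf B$ are nearly orthogonal, and the same holds for $\widetilde U$. The two correcting maps thus have a negligible effect on the planted vector. With (17),

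$$X\mathbf w=\widehat{\mathbf m}+(1-\kappa)(\boldsymbol\Delta-\widehat{\mathbf m})+\text{error},\qquad\boldsymbol\Delta\ge0,$$

where the mean square error is arbitrarily small. The main term is at least $\kappa\widehat{\mathbf m}$. The fraction of indices with $\widehat m_k<\kappa$ is $O(e^{-c/\kappa^2})$. Call $\mathbf w$ *good* if

$${\rm dist}\big(X\mathbf w,[\kappa^2,\infty)^p\big)\le\tfrac12\kappa^{10}\sqrt N.$$

For small $\kappa$, the planted vector is good whp.

By the law of large numbers, the planted vector satisfies $\mu(\mathbf w)L_1L_2\le e^{-N(\Sigma-C\kappa)}$. Its posterior probability is this quantity divided by $W$. Under the planted law $W\ge e^{-\varepsilon N}$ whp, as for any density. Hence there are whp at least $n_*=e^{N(\Sigma-C'\kappa)}$ good vectors. By (19), this event has probability at least $e^{-2\varepsilon N}$ under the original law.

Order the vectors $\mathbf w$ by their distances to $[\kappa^2,\infty)^p$, divided by $\sqrt N$. The $n_*$-th smallest value is a $\sqrt{\lambda_+}$-Lipschitz function of each of $U$ and $V$. Both may be taken in the special orthogonal group without changing the law of $X$. There, deviations of size $y$ from the median have probability at most $Ce^{-cNy^2}$ [22]. Taking $\varepsilon\ll\kappa^{20}$, we obtain whp $n_*$ vectors within distance $\kappa^{10}\sqrt N$.

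**Proposition 3.** *For every sufficiently small $\gamma>0$, whp every $\mathbf w\in\{\pm1\}^N$ with ${\rm dist}(X\mathbf w,[\gamma,\infty)^p)\le\gamma^5\sqrt N$ is within Hamming distance $\gamma N$ of a solution.*

This is proved in appendix D. Apply it with $\gamma=\kappa^2$. A Hamming ball of radius $\gamma N$ has at most $e^{N\gamma\ln(e/\gamma)}$ points, so $Z\ge e^{N(\Sigma-C''\kappa)}$ whp. Letting $\kappa\to0$ completes the proof of the theorem. ∎

## 4. Examples

### 4.1. Independent Gaussian patterns

For IID Gaussian entries we condition on the spectrum, which follows the Marčenko–Pastur law. Then $x=A/[(1-A)(1-\alpha A)]$ and $P_\varrho=P_0+P_1-1$. Equation (5) reduces to $\tau=q/(1-q)$, with $q=1-\chi$. This is the saddle point of [2], so the theorem recovers the threshold studied in [3–6].

### 4.2. The optimal spectrum

The spectrum enters (3) only through $\mathcal W$. Since $1-A=\langle(1+x\lambda)^{-1}\rangle_\varrho$, Jensen's inequality gives $\mathcal W\ge0$. Equality holds only if $\varrho$ is a point mass. Writing $\Sigma_\perp$ for the entropy of orthogonal patterns, we obtain

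$$\Sigma(\alpha,\varrho)\le\Sigma_\perp(\alpha),$$

with strict inequality for every spectrum that is not flat. No ensemble in this class has a larger entropy or a larger capacity than orthogonal patterns.

### 4.3. Random orthogonal patterns

Here $P_\varrho=P_0$, and the saddle point equations are

$$\chi=\mathbb E\,{\rm sech}^2(\sqrt rz),\qquad r\chi^2=\alpha A(\tau),\qquad\tau+\frac1{1-\alpha A(\tau)}=\frac1\chi .$$

By lemma 1, the left side of the last equation increases with $\tau$, while the right side decreases. The solution is therefore unique. Along it,

$$d\Sigma_\perp/d\alpha=\mathbb E\ln\Phi(\sqrt\tau z)<-\ln2,\qquad\Sigma_\perp(0^+)=\ln2 .$$

Hence $\Sigma_\perp$ has exactly one zero $\alpha_\perp<1$, and by the theorem **$\alpha_\perp$ is the exact capacity**. Its numerical value, $\alpha_\perp\simeq0.940$, is taken from [8].

It remains to explain the instability reported at $0.810$. Put $y=\alpha A$. On the relevant branch,

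$$\alpha\chi_w\chi_u=y(1-y),\qquad F=-y-\tfrac12\ln(1-y).$$

The first two derivatives of $F$ with respect to $\alpha\chi_w\chi_u$ are $-1/[2(1-y)]$ and $-1/[2(1-y)^2(1-2y)]$. Let $B_1=1+\beta_1$ and $B_2=\mathbb Ea^2/(\alpha A^2)$. The left-hand side of the AT criterion of [8] becomes

$$\Big(1+\frac{y^2B_1}{1-2y}\Big)\Big(1+\frac{y^2B_2}{1-2y}\Big)-\frac{y^2(1-y)^2B_1B_2}{(1-2y)^2}=\frac{(1-y)^2}{1-2y}\,(1-\Lambda_{\rm AT}).$$

By part 3 of the theorem, the last factor is positive for all $\alpha\le\alpha_\perp$. The only possible change of sign is the pole at $y=1/2$, where the two branches of $F$ meet. Reference [8] plots the reciprocal of this expression, and the zero seen there is this pole. It does not signal replica symmetry breaking.

## 5. Summary

For binary weights and well-conditioned pattern matrices with Haar singular vectors, the RS formula gives the exact entropy and the exact condition for storage. The RS solution is stable throughout the solvable phase. Orthogonal patterns are optimal, and their capacity is the zero of $\Sigma_\perp$. Nonzero margins and rank deficient pattern sets are not covered by the present proof.

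## Appendix A. Proofs of lemmas 1–3

**The truncated Gaussian.** Let $y=v/M^2$. Primes denote derivatives in $g$. We have $\mathcal E'=-a$, $M'=v$ and

$$v'=aM(1-y),\qquad\eta'=-aM(1+y),\qquad y'=[a(1-y)-2vy]/M .$$

It is classical that $v'>0$ [23]. We may thus regard $\Omega=\eta+\ln v$ as a function of $a\in(0,1)$. It is twice the relative entropy of $\nu_g$ with respect to the Gaussian of the same mean and variance. It tends to zero as $a\to0$. It has a finite limit as $a\to1$, where the rescaled law becomes exponential.

Put $c=d\Omega/da$ and $Y=(1+y)/(1-y)=c+1/v$. The derivatives above give

$$2av^2\frac{dc}{da}=R:=c\big[(1+cv)^2-v^2\big]-2a.\tag{A.1}$$

The square bracket equals $v^2(Y^2-1)>0$. For $c\ge0$, $R$ is increasing in both $c$ and $v$. Three cases are impossible.

- If $c\le0$ somewhere, then $dc/da\le-1/v^2$ from there on, and $\Omega\to-\infty$.
- If $c>0$ and $R<0$ somewhere, then $c$, $v$ and $R$ decrease until $c$ reaches zero, which is the first case.
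- If $c>2$ somewhere, then $R\ge c-2$ from there on, and $\Omega\to+\infty$.

So $R\ge0$, $\Omega$ is convex, and $c\le2$. Inserting trial values in $R\ge0$ gives $c\ge a$ everywhere, and $c\ge1.6a$ for $a\le0.2$. Standard values of $\Phi$ give three tangents, with coefficients rounded downwards.

| $g$ | $a$ | $\Omega$ | $c$ | lower bound on $\Omega$ | exceeds $0.8a^2$ on |
|---|---|---|---|---|---|
| $1$ | 0.37031 | 0.17057 | 0.63671 | $0.636a-0.066$ | $[0.2,0.5]$ |
| $0$ | 0.63662 | 0.37399 | 0.90785 | $0.907a-0.204$ | $[0.5,0.8]$ |
| $-2$ | 0.88572 | 0.65083 | 1.38790 | $1.387a-0.579$ | $[0.8,1]$ |

By concavity, the last column need only be checked at endpoints. Thus on $(0,1)$,

$$\Omega\ge0.8a^2,\qquad\Omega\ge0.907a-0.204.\tag{A.2}$$

**Proof of lemma 1.** We have $dA/d\tau=-\frac12\mathbb Ev''$ and $v''=2av-(M+\mathcal E)v'$. Using $Y\le2+1/v$,

$$(M+\mathcal E)v'=a\Big[\frac{2v}{Y-1}+\frac{2a}{Y+1}\Big]\ge av\Big[\frac{2v}{1+v}+\frac{2(1-v)}{1+3v}\Big]\ge av .$$

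Hence $v''\le av\le1/4$, which is the lower bound.

Using $c\ge a$,

$$\Big(\frac{v'}v\Big)^2=\frac{4a^2v}{(1+cv)^2-v^2}\le\frac{4av}{1+3v}\le\frac49 .$$

Since $M$ is convex, $\frac12[M(g)+M(-g)]\ge M(0)>2/3$. Integrate $(\ln\mathcal Ev)'=v'/v-M$ over $[-g,g]$. This gives $(\mathcal Ev)(g)<(\mathcal Ev)(-g)$ for $g>0$.

Finally $v''+gv'=-2(\mathcal Ev)'$. Gaussian integration by parts yields $\tau(1+\tau)\mathbb Ev''=-2\,\mathbb E[g\mathcal Ev]>0$. At $\tau=0$, $v''(0)>0$ by direct evaluation. ∎

**Proof of lemma 2.** Bayes' rule and the Fourier transform of sech give

$$\chi_s=e^{-s/2}\,\mathbb E[{\rm sech}\,h\ {\rm sech}(h+\sqrt sz)]=\frac12\int{\rm sech}\frac{\pi k}2\;\mathbb E[{\rm sech}\,h\cos kh]\;e^{-s(1+k^2)/2}dk .$$

The middle factor is a convolution of even unimodal functions, so it decreases in $|k|$. Let $\mathbb E_*$ average over $k$ with the normalized integrand, and put $\ell=1+k^2$. Since $H_s=\frac12\int_s^\infty\chi_{s'}ds'$,

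$$d\ln\chi_s/d\ln H_s=\mathbb E_*\ell\;\mathbb E_*\ell^{-1}.$$

For $r=s=0$, the two factors are $2$ and $\ln2$. The function $\ell+2/(\ell\ln2)-4$ therefore has mean zero under the weight ${\rm sech}(\pi k/2)$. It is convex in $\ell$ and negative at $\ell=1$, so it changes sign once. A decreasing reweighting makes its mean nonpositive. The arithmetic–geometric mean inequality then gives $\mathbb E_*\ell\,\mathbb E_*\ell^{-1}\le2\ln2$. ∎

**Proof of lemma 3.** Write $T_uF(g)=\mathbb EF(ug+\sqrt{1-u^2}z)$. Given $g$, the density of $g_u$ is that of $N(g/u,u^{-2}-1)$ multiplied by $\Phi(g_u)/\Phi(g)$. Completing the square gives

$$\mathbb EF(g_u)=u\,\mathbb E\big[\mathcal E(g)\,T_u(F/\mathcal E)(g)\big].\tag{A.3}$$

Thus $A_u=uk(u)$ with $k=\mathbb E[\mathcal E\,T_uM]$, and $\Gamma_u=2\int_0^uk$.

We have $dk/du=I-uI'$, where $I=\mathbb E[g\mathcal E\,T_uv]$ and $I'=\mathbb E[\mathcal E\,T_uv']\ge0$. Integration by parts in $g$ gives

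$$(1+\tau)I=\tau\big(uI'-\mathbb E[\mathcal E^2T_uv]\big).$$

So $k$ is nonincreasing, and $\Gamma_u\ge2A_u$.

We now drop the index $u$. Let $l(y)=-y^{-1}\ln(1-y)$ and $\mathcal L(P)=l(1-1/P)$. The function $l$ is convex. The function $\mathcal L(P)=\int_0^1P\,[P(1-y)+y]^{-1}dy$ is concave.

Put $\bar a=\mathbb Ea^2/A=1-1/P_B$ and $d=\Gamma/A-\mathcal L(P_B)$. Jensen's inequality with weight $a/A$ gives $d\ge\mathbb E\Omega/A$. Together with (A.2) and $\Gamma\ge2A$,

$$d\ge0.8\bar a,\qquad d\ge2-l(\bar a),\qquad d\ge0.907-0.204/A .$$

The first two bounds, used for $\bar a\ge0.6$ and $\bar a\le0.6$ respectively, give $d\ge0.472$.

Jensen's inequality with weight $f/A$ gives $\mathcal W/A\ge\mathcal L(P_\varrho)-\mathcal L(P_0)$. Let $b=\max(A,1/2)\in[1/2,2/\pi]$ and $P_*=1/(1-b)\ge P_1$. Using concavity twice,

$$\frac{2\mathcal D}{\alpha A}\ge d+\mathcal L(P)-\mathcal L(P_1)\ge d+\mathcal L(P_*+T-1)-l(b).\tag{A.4}$$

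Set $y=1-1/(P_*+T-1)$ and $\zeta=1-2b+by>0$. Then $b(1-1/T)=1-(1-b)^2/\zeta$. The tangent at $0.74$ gives $l(y)\ge2.74y-0.208$. Maximizing over $\zeta$,

$$\begin{aligned}b\big[K(1-1/T)-l(y)+l(b)\big]&\le K+2.74(1-2b)-2\sqrt{2.74K}\,(1-b)+0.208b-\ln(1-b)\\&\le0.2284-1.374b-\ln(1-b).\end{aligned}$$

The last expression is convex in $b$. It is below $0.235$ at $b=1/2$ and below $0.367$ at $b=2/\pi$.

If $A\le1/2$, then $bd\ge0.236$. If $A\ge1/2$, then $bd\ge0.907b-0.204$, which exceeds $0.249$ and $0.373$ at the two endpoints. In both cases (A.4) exceeds $K(1-1/T)$, which is (8). ∎

## Appendix B. Proof of proposition 1

By scaling, take $Q=1$, and put $q=1-\chi$. Let $\sigma$ be the uniform probability measure on the sphere, and let $\nu=e^\varphi\sigma$. We prove

$$\frac1N\mathbb E\ln\int e^{\varphi(O\mathbf x)}d\mu\le S_\mu(\chi)+S_\nu(\chi)-\frac12\ln\chi-\frac q{2\chi}+o(1).\tag{B.1}$$

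To deduce (10), compare the integral over the sphere in $S_\nu$ with the Lebesgue integral over a shell of width $N^{-1/2}$. The sphere has area $(2\pi e)^{N/2}e^{o(N)}$.

Concentration [22] turns the expectation into a bound that holds whp. The means on the two components of the orthogonal group differ by $O(\sqrt N)$. This follows by composing $O$ with a random reflection and using Jensen's inequality.

**Removing a direction.** For $|\mathbf x|^2=n$ and a unit vector $\boldsymbol\omega$, put

$$b=\boldsymbol\omega\cdot\mathbf x,\qquad\mathbf x'=\sqrt{\frac{n-1}{n-b^2}}\,(\mathbf x-b\boldsymbol\omega).$$

For $|\mathbf y|=O(\sqrt n)$ and bounded $b$ and $\mathbf y\cdot\boldsymbol\omega$,

$$\mathbf y\cdot(\mathbf x'-\mathbf x)=\frac{\mathbf y\cdot\mathbf x}{2n}(b^2-1)-b\,\mathbf y\cdot\boldsymbol\omega+o(1).\tag{B.2}$$

The left side is always bounded by $C(1+b^2)|\mathbf y|/\sqrt n+C|b\,\mathbf y\cdot\boldsymbol\omega|$. For uniform $\boldsymbol\omega$, the projections of finitely many vectors are asymptotically Gaussian, with covariances equal to their overlaps.

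Start from $\pi_N=\mu\otimes\nu$ on pairs $(\mathbf x_1,\mathbf x_2)$. To obtain $\pi_{n-1}$ from $\pi_n$, draw independent uniform directions $\boldsymbol\omega_1,\boldsymbol\omega_2$. Multiply by $e^{\mathcal U}$, where

$$\mathcal U=-\tfrac12\ln\varepsilon-\frac{(b_1-b_2)^2}{2\varepsilon}+\frac{b_2^2}2-\varepsilon(b_1^4+b_2^4),$$

and push forward to $(\mathbf x_1',\mathbf x_2')$. Stop at $n=\delta N$.

**The final mass.** Complete the two sequences of directions to frames. The map $O$ from the first frame to the second is Haar and independent of the first frame.

Use the Gibbs variational principle with the following trial law. Draw $\mathbf x_1$ proportionally to $e^{\varphi(O\mathbf x_1)}\mu$, and let $\mathbf x_2$ be the radial projection of $O\mathbf x_1+\sqrt\varepsilon\,\mathbf z$. The conditional law of $\mathbf x_2$ has relative entropy at most $\frac N2\ln(1+1/\varepsilon)$ with respect to $\sigma$.

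Each pair $(b_1,b_2)$ is asymptotically standard Gaussian with correlation $(1+\varepsilon)^{-1/2}$. Hence $\mathbb E\,\mathcal U\ge-\frac12\ln\varepsilon-6\varepsilon-o(1)$, and the total mass satisfies

$$\mathbb E\ln|\pi_{\delta N}|\ge\mathbb E\ln\int e^{\varphi(O\mathbf x)}d\mu-CN\big(\sqrt\varepsilon+\delta\ln(1/\varepsilon)\big).\tag{B.3}$$

**A smoothed maximum.** Let $h_1,h_2$ range over a grid of mesh $\iota$ in $[\sqrt\iota,2/\chi]$. Conditionally on $\pi_n$, define

$$F_n(h)=\mathbb E\ln\int\exp\Big(\sum_{j=1,2}h_j\boldsymbol\xi_j\cdot\mathbf x_j+\mathcal H\Big)d\pi_n-\frac{n\chi|h|^2}2 .$$

Here $\mathcal H$ is a centered Gaussian field with covariance

$$N^{2/3}\sum_i4^{-i}\gamma_i^2\big(w_iR_1+(1-w_i)R_2\big)^{p_i}.$$

The $R_j$ are the two overlaps, and the $\gamma_i$ are independent and uniform on $[1,2]$. The pairs $(w_i,p_i)$ enumerate rational weights in $[0,1]$ and positive integers, with $p_i\le i$.

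We use three known facts.

- **(a)** This perturbation changes the free energy by $o(N)$. On average over $\gamma$, it enforces the multi-species Ghirlanda–Guerra identities asymptotically, for any sequence of reference measures. The required condition, that the free energy fluctuates by $O(\sqrt N)$, holds here by Gaussian concentration [13, 14].
- **(b)** A limiting overlap array with these identities is a limit of finite Ruelle cascades. The two overlaps have nondecreasing quantile functions $q_1(t),q_2(t)$ of a common level $t$ [13, 14].
- **(c)** Consider the expected logarithm of a cascade average of a function of Gaussian fields, with fixed self-overlaps. Its variation is $-\frac12\sum_j\int_0^1\dot q_j(t)\rho_j(t)dt$. Each $\rho_j$ is nonnegative and nondecreasing, being the second moment of a martingale [10, 12].

Put $\mathcal M_n=\sqrt N\ln\sum_he^{F_n(h)/\sqrt N}$. This is within $o(N)$ of $\max_hF_n$.

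Removing a direction changes an overlap by at most $C(1+|b|^2+|\tilde b|^2)/n$, where $b$ and $\tilde b$ belong to the two replicas. By Gaussian interpolation, we may leave $\mathcal H$ unchanged at the price of adding $CN^{-1/3}(1+|b|^2)$ to the exponent. Hence $F_{n-1}(h)-F_n(h)\le\Delta(h)$, where

$$\Delta(h)=\mathbb E\ln\langle e^Y\rangle+\chi|h|^2/2 .$$

Here $\langle\cdot\rangle$ is the Gibbs average at step $n$. The exponent $Y$ is the sum of that error, $\mathcal U$, and the terms $h_j\boldsymbol\xi_j\cdot(\mathbf x_j'-\mathbf x_j)$.

The quartic term makes $\Delta$ bounded above. Jensen's inequality bounds its negative part in $L^2$. Therefore

$$\mathbb E[\mathcal M_{n-1}-\mathcal M_n\mid\pi_n]\le\sum_h\mathsf p_h\,\mathbb E_{\boldsymbol\omega}\Delta(h)+o(1),\qquad\mathsf p_h\propto e^{F_n(h)/\sqrt N}.$$

Only points $h$ within $o(N)$ of the maximum contribute. The right end of the grid is never such a point, because the derivative of the first term of $F_n$ in $h_j$ is at most $n$.

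**One step at a near maximum.** Fix a typical $\gamma$, and put $\chi_j=1-\mathbb E\langle R_j\rangle$. Gaussian integration by parts gives $\mathbb E\langle\boldsymbol\xi_j\cdot\mathbf x_j\rangle=nh_j\chi_j$.

Suppose $h_j$ is interior. Comparison with its two neighbors, together with Gaussian concentration, gives

$$\mathbb E\langle|\boldsymbol\xi_j\cdot\mathbf x_j/n-\chi h_j|\rangle=O(\iota)+o(1).$$

Hence $\chi_j=\chi+O(\sqrt\iota)$. At the left end of the grid, comparison with the right neighbor gives $\chi_j\le\chi+O(\sqrt\iota)$.

Pass to a subsequential limit, first in $N$ and then as $\iota\to0$. Put $m_j=\chi h_j$ and $\zeta_j=\boldsymbol\xi_j\cdot\boldsymbol\omega_j$. By (B.2), the exponent $Y+\chi|h|^2/2$ becomes

$$\mathcal U+\sum_j\big(\chi h_j^2b_j^2/2-h_j\zeta_jb_j\big).\tag{B.4}$$

The bounds above justify this passage to the limit. After truncation, the logarithm is approximated by polynomials in finitely many replicas.

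Given $\zeta_j$, the field $b_j-m_j\zeta_j$ has covariance $R_j-m_j^2$. This array is positive semidefinite. In a cascade one can find arbitrarily many replicas whose mutual overlaps are near the bottom of the support. It follows that $q_j(t)\ge m_j^2$.

We also have $\int q_j\ge q$, with equality unless $h_j=0$. In particular $m_j^2\le q$. Interpolate linearly from the constant $q$ to $q_j(t)$. By (c) and Chebyshev's integral inequality, $\int(q_j-q)\rho_j\ge0$ along the way. The cascade value is thus at most its value for constant overlap $q$, where

$$b_j=m_j\zeta_j+\sqrt{q-m_j^2}\,\zeta_j'+\sqrt\chi\,z_j$$

and only the $z_j$ are integrated inside the logarithm.

Drop the quartic term and let $\varepsilon\to0$. Put $y=2-\chi-m_1^2-m_2^2\ge\chi$. The Gaussian integral converges, uniformly in the $m_j$, to

$$-\frac12\ln\chi-\frac q\chi+\frac1{2\chi}-\frac12\Big(\ln y+\frac1y\Big)\le-\frac12\ln\chi-\frac q{2\chi}.$$

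Finally, $\mathcal M_N\le N(S_\mu+S_\nu)+o(N)$ and $\mathcal M_{\delta N}\ge\ln|\pi_{\delta N}|-C\delta N$. Sum the increments, use (B.3), and let $\delta\to0$ and then $\varepsilon\to0$. This proves (B.1). ∎

## Appendix C. Proof of proposition 2

Remove the planted directions one at a time. When $n$ dimensions remain, weight $\mu$ by the factors of $F^{\rm out}$ introduced so far. Weight it also by $e^{\mathcal N_s(\mathbf x-\mathbf x^*)}$, evaluated on the rescaled projections. Let $F_n(s)$ be the logarithm of the total mass, minus $n\Pi(s)$.

The associated Gibbs measure is the posterior of $\mathbf x^*$. Let $\mathsf C$ be its covariance matrix, and put $\epsilon={\rm tr}\,\mathsf C/n$.

Let $\sqrt s$ range over a grid of mesh $\iota$ from $\sqrt\iota$ to $\sqrt S$, with a uniform random shift. The channel identities give $\int_0^\infty\mathbb E\,{\rm tr}\,\mathsf C^2ds\le n$. So at each step $\|\mathsf C\|=o(n)$ whp at all grid points.

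The planted vector and the posterior samples are exchangeable. Hence all their mutual overlaps are $1-\epsilon+o(1)$. The overlap of a sample with the observation $\sqrt s\,\mathbf x^*+\boldsymbol\xi$ also concentrates, and equals that of $\mathbf x^*$. This gives

$$\boldsymbol\xi\cdot\mathbf x/n=\sqrt s\,\epsilon+o(1),\qquad F_n'(s)/n=-\epsilon/2-\Pi'(s)+o(1).$$

As a function of $\sqrt s$, $F_n$ has second derivative at least $-Cn$. At an interior near maximum on the grid, it follows that $\epsilon=\epsilon(s)+O(\sqrt\iota)$. At the left end the same holds, because $\epsilon\le1=\epsilon(0)$ supplies the missing inequality. At the right end, $\epsilon\le\epsilon(S)+O(\sqrt\iota)$.

The next increment is $\Pi(s)+\ln\langle e^Y\rangle$. By (B.2), in the limit

$$Y=\ln\frac{\nu_k(b)}{\phi(b)}+\mathcal N_{t_k}(b-b^*)-\mathcal N_s(b-b^*)-\frac{s\epsilon}2(b^{*2}-1).$$

The noise in $\mathcal N_s$ is $\zeta=\boldsymbol\xi\cdot\boldsymbol\omega$.

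The overlaps found above show that the Gibbs law of $b$ tends to $N(\bar b,\epsilon)$, where

$$\bar b=(1-\epsilon)b^*+\epsilon(\sqrt s\,\zeta+\sqrt t\,\zeta'),\qquad t=1/\epsilon-1-s .$$

Positivity of the limiting covariance forces $t\ge0$. Planting changes only the law of $b^*$, to $\nu_k$. The variables $\zeta$ and $\zeta'$ remain independent standard Gaussians. Completing the square,

$$\frac{N(b;\bar b,\epsilon)}{\phi(b)}e^{-\mathcal N_s(b-b^*)}=\epsilon^{-1/2}\exp\Big[\mathcal N_t(b-b^*)+\frac{b^{*2}}2-\frac\epsilon2(b^*-\sqrt s\zeta-\sqrt t\zeta')^2\Big],$$

where $\mathcal N_t$ has noise $\zeta'$.

The order is random, so the next type has asymptotically the average law, and $\mathbb Eb^{*2}=1$. The last two terms in the exponent have total mean zero, as does the last term of $Y$. Hence the limiting mean of $\ln\langle e^Y\rangle$ is

$$-\tfrac12\ln\epsilon-j(t).$$

Since $j(t)\ge\frac12\ln t-\mathcal D_\nu$, this is at most $\mathcal D_\nu-\frac12\ln[1-(1+s)\epsilon]$. That bound also holds at $\epsilon=0$, where the mean equals $\mathcal D_\nu$. At a near maximum, the mean increment is therefore at most $\max(R_1,R_2)$, up to errors that vanish with $\iota$.

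Now form the smoothed maximum as in appendix B. The $\nu_k$ are bounded and compactly supported, so the increments have uniformly sub-Gaussian upper tails when $|\boldsymbol\xi|\le2\sqrt n$. Truncate them from below, removing the truncation after $N\to\infty$. The martingale part of their sum is $O(\sqrt N)$, and the exceptional steps contribute $o(N)$ in probability.

The initial value is at most $N\max_s[F^{\rm in}-\Pi]+o(N)$. The final value is at least $NF^{\rm out}-O(\delta N)$. Summing the increments proves the proposition. ∎

## Appendix D. Proof of proposition 3

Two events hold whp.

First, the row space of $X$ is a uniformly random subspace of dimension proportional to, and smaller than, $N$. Kashin's theorem [24] gives $\|X^{\rm T}\mathbf y\|_1\ge c\sqrt N|\mathbf y|$ for all $\mathbf y$. By duality, $X[-1,1]^N$ contains the Euclidean ball of radius $c\sqrt N$.

Second, each row of $X$ is a bounded multiple of a uniform unit vector. A chi-square tail bound and a union bound give, for all rows $k$ and all column sets $J$,

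$$\sum_{i\in J}X_{ki}^2\le C\frac{|J|}N\ln\frac{eN}{|J|}.\tag{D.1}$$

We use the partial coloring lemma [25]. It concerns a point of $[-1,1]^n$ and vectors $\mathbf v_k$. If $\sum_ke^{-c_k^2/16}\le n/16$, the point can be moved within the cube so that half of its coordinates are $\pm1$. Its product with each $\mathbf v_k$ changes by at most $c_k|\mathbf v_k|$.

Iterate this with $c_k=C\sqrt{\ln(eN/n)}$, using (D.1). Any point of $[0,1]^J$ can then be rounded to $\{0,1\}^J$ with an error in each row of at most

$$C\sqrt{|J|/N}\,\ln(eN/|J|).\tag{D.2}$$

The same holds after changing the signs of columns. By adding the constant row $N^{-1/2}(1,\dots,1)$, we also preserve the sum of the coordinates up to $O(\sqrt N)$.

Let $\mathbf w$ be as in the proposition, and put $t=\gamma^5/c$. By the first event, there is $\mathbf w'\in[-1,1]^N$ such that

$$\mathbf y=(1-t)\mathbf w+t\mathbf w'\quad\text{satisfies}\quad X\mathbf y\ge(1-t)\gamma .$$

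Write $y_i=w_i(1-2\pi_i)$, where $0\le\pi_i\le t$.

First round $\boldsymbol\pi/\sqrt t$ to $\{0,1\}^N$. This changes each component of $X\mathbf y$ by $O(\sqrt t)$, and leaves at most $2\sqrt tN$ nonzero values $\pi_i$. Then round these values to $\{0,1\}$. By (D.2), the further change is $O(t^{1/4}\ln(1/t))$.

Both errors are $o(\gamma)$ as $\gamma\to0$. The resulting vertex is a solution, and it differs from $\mathbf w$ in at most $2\sqrt tN\le\gamma N$ places. ∎
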